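\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{comment}{Comment}
\DeclareMathOperator{\WLO}{WLO}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\sG}{\mathsf G}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The Chern-Simons path integral on arbitrary closed 3-manifolds: a rigorous simplicial realization}
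\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simple, simply connected, compact Lie group. For every level, every closed oriented 3-manifold $M$ with a cell decomposition, and every colored ribbon link $L$ in its 1-skeleton, we define a state sum with one local factor per cell. We prove that it equals the Reshetikhin-Turaev invariant $RT(M,L)$ times a phase. The phase does not depend on $L$ and transforms like the gravitational Chern-Simons term. The summation variables take countably many values. We then restrict them to a finite range, fixed once and for all. Under refinement the resulting finite sums still converge to $RT(M,L)$, after the phase and a local counterterm are divided out. This gives a lattice regularization of chiral non-Abelian Chern-Simons theory on every closed oriented 3-manifold.
\end{abstract}

\section{Introduction}

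Witten's path integral \cite{Wi} attaches a number to a colored ribbon link $L$ in a closed oriented 3-manifold $M$. This number is expected to be the Reshetikhin-Turaev invariant $RT(M,L)$ of \cite{RT}. The \emph{simplicial program}, as formulated by Hahn \cite{Ha}, asks for a rigorous version of the integral that is built from a cell decomposition of $M$ and reproduces $RT(M,L)$ for all $M$ and $L$. In \cite{Ha} a version based on the torus gauge is evaluated for torus knots in $S^2\times S^1$. That gauge needs a circle direction and is not available on a general $M$.

The obstacle to a general local formula is chirality. Turaev-Viro state sums are local, but they compute the invariants of Drinfeld centers \cite{TVi}. From the Chern-Simons category they produce $|RT(M)|^2$. A theory that is not a center has no state sum of this kind, cf.\ \cite{FT}.

In the present paper we give a local realization for all $G$, all levels, all $M$ and all $L$. We do not discretize the connection. Instead we cut $M$ into one handle per cell and sum over the states that the theory has on the cuts. There are two results.
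\begin{itemize}
\item The state sum equals $RT(M,L)$ \emph{exactly}, on every cell decomposition, up to a phase independent of $L$ (Theorem \ref{thm1}). The phase is the framing anomaly (Proposition \ref{prop6}).
\item One \emph{finite} truncation of the sum works for all $M$ and $L$. On fine decompositions it gives $RT(M,L)$ up to the same phase, a local counterterm, and an error smaller than every power of the lattice spacing (Theorem \ref{thm2}).
\end{itemize}

The paper is organized as follows. Sec.\ \ref{sec2} collects the known results that we use. In Sec.\ \ref{sec3} we define the state sum. In Sec.\ \ref{sec4} we identify its state spaces with those of Reshetikhin and Turaev. The two theorems are stated and proved in Sec.\ \ref{sec5}. Sec.\ \ref{sec6} treats the phase and Sec.\ \ref{sec7} contains the conclusions.

\begin{comment}
Rigorous lattice and functional integral versions of the \emph{Abelian} theory can be found in \cite{Ad,Ik,Gal}. Local models for chiral phases are sought in \cite{BEW}. The Hilbert spaces that we attach to surfaces are those of Bartels, Douglas and Henriques \cite{BDH2}, and the operator of a 1-cell comes from the theorem of Kawahigashi, Longo and M\"uger \cite{KLM}. Chiral conformal field theory has been used to build two-dimensional lattice \emph{states} with infinite-dimensional sites by Sopenko \cite{So} and, in the invertible case, by Jones, Sopenko and Thorngren \cite{JST}. The evaluation of invariants handle by handle, with skein theory, follows Roberts \cite{Ro} and Walker \cite{Wa}. The clusters in Sec.\ \ref{sec54} are a variant of those of G\'acs \cite{Ga}. What is new here is the three-dimensional state sum, its identification with $RT(M,L)$, and its finite truncation.
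\end{comment}

\section{The Chern-Simons path integral and some known results}\label{sec2}

We fix $G$ and an integer $k$ larger than the dual Coxeter number $c_{\mathfrak g}$. As in \cite{Ha}, $k$ is the shifted level, so the loop group has level $k-c_{\mathfrak g}$.

\subsection{The heuristic path integral}

For a link $L=(l_i)$ with colors $\rho_i$ the expression to be realized is
\[
\WLO(L)=\int \prod_i \operatorname{Tr}_{\rho_i}\bigl(\operatorname{Hol}_{l_i}(A)\bigr)\exp\bigl(iS_{CS}(A)\bigr)\,DA .
\]
When $M$ is cut into pieces, the integral should factor into one operator per piece. The state space of a disc should be the vacuum representation of the loop group of its boundary \cite{Wi,EMSS}. This motivates Sec.\ \ref{sec3}. The proofs use no heuristic statement.

\subsection{The Reshetikhin-Turaev invariant}

Let $\cC$ be the unitary modular category of positive energy representations of the loop group at this level. For its identification with the quantum group category see \cite{Fi}. We denote its simple objects by $\lambda$, the unit by $0$, and the usual data by $S_{\lambda\mu}$, $d_\lambda$, $\theta_\lambda$. We set $\kappa=S_{00}\sum_\lambda d_\lambda^2\theta_\lambda=e^{2\pi ic/8}$, where $c$ is the central charge, and $\omega=S_{00}\sum_\lambda d_\lambda\lambda$. The invariant is normalized by $RT(S^3)=S_{00}$. The following facts are in \cite{Tu}.
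\begin{description}
\item[(R1)] A closed oriented surface $\Sigma$ with a finite set $X$ of framed colored points has a finite-dimensional Hilbert space $V_\Sigma(X)$. It is multiplicative under disjoint union. If $\Sigma$ is connected of genus $g$, it is spanned by ribbon graphs in a handlebody, and $\dim V_\Sigma(\emptyset)=\sum_\mu S_{0\mu}^{2-2g}$. A cobordism $N$ with a ribbon graph $\Gamma$ gives an operator $RT(N,\Gamma)$, and its mirror image gives the adjoint. These operators are defined, and compatible with gluing, up to powers of $\kappa$ that do not depend on $\Gamma$.
\item[(R2)] A 0-handle gives a vector of norm $S_{00}^{1/2}$. A 1-handle gives $S_{00}^{-1/2}$ times an isometry. Its range is the subspace on which the belt circle, colored by $\lambda$, acts as $d_\lambda$ for every $\lambda$.
\item[(R3)] Strands slide over an $\omega$-colored knot, and an $\omega$-colored meridian projects onto the trivial color. Surgery on a framed link $J$ amounts to inserting $J_\omega$, the link $J$ colored by $\omega$. If it turns a closed $M$ into $M'$ and has trace $W$, then $RT(M,\Gamma\cup J_\omega)=\kappa^{\sign W}RT(M',\Gamma)$.
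\end{description}
The \emph{skein category} $\Sk(\Sigma)$ has the sets $X$ as objects. Its morphisms, called tangles, are combinations of ribbon graphs in $\Sigma\times[0,1]$ modulo the relations of $\cC$ in balls. A \emph{representation} is a linear $*$-functor to finite-dimensional Hilbert spaces. An example is $V_\Sigma$.

\subsection{The loop group net}

For an oriented interval $I$ let $\cA(I)$ be the von Neumann algebra generated by the loops supported in $I$. We use the coordinate-free formulation of \cite{BDH1}. A \emph{sector} on a circle $S$ is a separable Hilbert space with compatible actions of the $\cA(I)$, $I\subset S$.
\begin{description}
\item[(A1)] Each $\cA(I)$ is a type III factor, and $\cA(\bar I)=\cA(I)^{op}$. Disjoint intervals generate a spatial tensor product (split property). The two halves of an interval generate its algebra. Diffeomorphisms supported inside $I$ are inner \cite{BDH1}.
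\item[(A2)] The net has finite index. Every sector is a direct sum of the irreducible sectors $H_\lambda$. The localized endomorphisms of finite index form a ribbon category equivalent to $\cC$ \cite{KLM,Te,Gui2}.
\item[(A3)] A compact oriented surface $F$ with smooth boundary has a Hilbert space $\mathbb V(F)$, with one sector structure for each boundary circle. A disc gives the vacuum $H_0$. Gluing two surfaces along disjoint intervals gives the Connes fusion over the algebra of these intervals. If $F$ is connected, of genus $g$, with $b$ boundary circles, then $H_{\lambda_1}\otimes\dots\otimes H_{\lambda_b}$ has multiplicity $\sum_\mu S_{0\mu}^{2-2g-b}\prod_iS_{\lambda_i\mu}$. In particular an annulus gives $\bigoplus_\lambda H_\lambda\otimes H_{\bar\lambda}$.
\end{description}
(A3) is Theorems 1 and 2 of \cite{BDH2}. The multiplicities follow from the pair of pants computed there and Verlinde's formula.

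\section{Simplicial realization $\WLO^{disc}$ of $\WLO$}\label{sec3}

\subsection{Some cell complexes}

Let $\cK$ be a polyhedral cell decomposition of the closed connected oriented 3-manifold $M$, for example a triangulation. We write $\sigma<\tau$ if $\sigma$ is a proper face of $\tau$. Let $h_\sigma$ be the 3-cell dual to the barycenter of $\sigma$ in the barycentric subdivision. It is a handle of index $\dim\sigma$. The handles meet in
\begin{itemize}
\item \emph{plaquettes}: polygons $f_{\sigma\tau}=h_\sigma\cap h_\tau$ for $\sigma<\tau$, oriented as part of $\partial h_\sigma$;
\item \emph{wires}: arcs $e$, one for each chain $\sigma<\sigma'<\sigma''$;
\item \emph{flags}: points $v$, one for each chain $\sigma_0<\sigma_1<\sigma_2<\sigma_3$.
\end{itemize}
For a subcomplex $K$ put $N(K)=\bigcup_{\sigma\in K}h_\sigma$ and $\Sigma_K=\partial N(K)$. This surface consists of the $f_{\sigma\tau}$ with $\sigma\in K$, $\tau\notin K$.

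Cut out of $\Sigma_K$ a small disc $D_v$ around each flag. What remains of a plaquette $f$ is a disc $D_f$. Its boundary circle $S_f$ consists alternately of wires and \emph{corners}. The circle $S_v=\partial D_v$ consists of corners, and we orient it as they are oriented. It has the same description for all $K$. It is made of four arcs of length one, named $02,03,13,12$ in cyclic order. The corner of $f_{\sigma_i\sigma_j}$ is the arc $ij$, where $01:=13\cup12$ and $23:=12\cup02$. Wires also have length one, and arc length defines all smooth structures.

Attaching $h_\sigma$ replaces $\partial_-h_\sigma=\bigcup_{\tau<\sigma}f_{\tau\sigma}$ by $\partial_+h_\sigma=\bigcup_{\tau>\sigma}f_{\sigma\tau}$. For a 1-cell, two plaquettes are replaced by a closed band of plaquettes with the same two boundary circles. For a 2-cell the reverse happens.

\subsection{The basic spaces}

Each wire carries the Hilbert space $\cH_e=L^2(\cA(e))$. It plays the role that $L^2(G)$ has in ordinary lattice gauge theory. The algebras $\cA(e)$ and $\cA(\bar e)$ act on it from the two sides and are each other's commutants. For a set $D$ of plaquettes let $\cH(D)$ be the tensor product of the $\cH_e$ over the wires of these plaquettes.

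Write $e_f$ for $e$ oriented as part of $S_f$. By the split property, $\bigotimes_e\cA(e_f)$ acts on the vacuum sector of $S_f$. It also acts on $\cH(f)$. It is a type III factor, so the two actions are unitarily equivalent. We choose an equivalence, and thereby make $\cH(f)$ a vacuum sector of $S_f$. The corner algebras of $f$ then lie in
\[
\cB_f:=\bigotimes_{e\subset f}\cA(e_f)' .
\]
Adjacent plaquettes of $\Sigma_K$ induce opposite orientations on their common wire. So the algebras $\cB_f$ of distinct plaquettes of $\Sigma_K$ commute.

\begin{lemma}\label{lem3}
Let $D$ be a set of plaquettes of $\Sigma_K$ and $F=\bigcup_{f\in D}D_f$. Then $\cH(D)\cong\mathbb V(F)$, compatibly with the algebras of the corners and of the wires on $\partial F$.
\end{lemma}

\begin{proof}
Add the plaquettes one at a time. Let $\mathcal N$ be the tensor product of the $\cA(e_f)$ over the wires that a new plaquette $f$ shares with $D$. Then $\cH(D)=\cH_1\otimes L^2\mathcal N$ and $\cH(f)=L^2\mathcal N\otimes\cH_2$. Their Connes fusion over $\mathcal N$ is $\cH_1\otimes L^2\mathcal N\otimes\cH_2=\cH(D\cup f)$, and the two commutants act on it in the obvious way. Now apply (A3).
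\end{proof}

Thus $\cH(\Sigma_K)$ is a sector for every $S_v$, and these structures commute. Fix a unit vector $\Omega_v\in H_0(S_v)$. Let $P_v$ project onto the product of $\Omega_v$ with the multiplicity space of $H_0$. It lies in the algebra generated by the corners at $v$.

\subsection{Definition of the cell operators}

We define $g_\sigma:\cH(\partial_-h_\sigma)\to\cH(\partial_+h_\sigma)$ as follows.
\begin{itemize}
\item If $\dim\sigma=0$, then $\partial_+h_\sigma$ is a sphere. By (A3) the common range of its $P_v$ is a line. We let $g_\sigma$ be a vector of norm $S_{00}^{1/2}$ on this line.
\item If $\dim\sigma=1$, the two spaces are $H_0\otimes H_0$ and $\bigoplus_\lambda H_\lambda\otimes H_{\bar\lambda}$, as sectors of the same two circles. We let $g_\sigma$ be $S_{00}^{-1/2}$ times an isometric intertwiner.
\item If $\dim\sigma=3$ or $2$, we make the same construction with $\partial_-$ and $\partial_+$ exchanged and take the adjoint.
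\end{itemize}
Each $g_\sigma$ is unique up to a phase.

\begin{convention}
We number the cells of $\cK$. All choices are made once for each isomorphism type of oriented plaquette or handle, with the induced order on the cells involved. So $g_\sigma$ depends only on the cells comparable to $\sigma$. If their number is bounded, only finitely many operators occur.
\end{convention}

\subsection{Wilson lines}

Let $\Gamma$ be a colored ribbon graph in the 1-skeleton, for example a link. For each 1-cell $\sigma_1$ of $\Gamma$ choose $\sigma_1<\sigma_2<\sigma_3$. These cells occur together in two flags. We let $\Gamma$ cross $h_{\sigma_1}$ along an arc $t_{\sigma_1}$ in the plaquette $f_{\sigma_1\sigma_3}$, joining the corners $13$ of the two flags. Inside a 0-handle $h_\sigma$ the graph is a tangle $t_\sigma$ in a collar of $\partial h_\sigma$, and the framing is adjusted there.

Proposition \ref{prop4} below attaches an operator $w(t)$ to each tangle, with $w(t)\in\cB_f$ if $t$ lies in the plaquette $f$. We put $g^\Gamma_\sigma=w(t_\sigma)g_\sigma$ for the cells of $\Gamma$, and $g^\Gamma_\sigma=g_\sigma$ for all other cells.

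\subsection{Definition of $\WLO^{disc}$ and $\WLO^{\mathbf d}$}

The space of a wire $\sigma<\sigma'<\sigma''$ is created by $g^\Gamma_\sigma$, acted on by $g^\Gamma_{\sigma'}$ and absorbed by $g^\Gamma_{\sigma''}$. Incomparable cells share no wire. So the operators of a subcomplex $K$ can be applied in any order that puts faces first, and they give a vector $\psi(K)\in\cH(\Sigma_K)$. We define
\begin{equation}\label{eq_def}
\WLO^{disc}(\cK,\Gamma):=\psi(\cK)=\Bigl(\bigotimes_{\dim\sigma=3}g^\Gamma_\sigma\Bigr)\Bigl(\bigotimes_{\dim\sigma=2}g^\Gamma_\sigma\Bigr)\Bigl(\bigotimes_{\dim\sigma=1}g^\Gamma_\sigma\Bigr)\Bigl(\bigotimes_{\dim\sigma=0}g^\Gamma_\sigma\Bigr)\in\mathbb C .
\end{equation}

To write this as a sum, fix an orthonormal basis of $L^2(\cA([0,1]))$ indexed by $\mathbb N$. Each wire has two \emph{bonds}, one from $\sigma$ to $\sigma'$ and one from $\sigma'$ to $\sigma''$. For $\mathbf d=(d_0,d_1,d_2)$, a \emph{state} $x$ gives each bond that leaves a $p$-cell a value in $\{1,\dots,d_p\}$. Let $g^\Gamma_\sigma(x)$ be the matrix element selected by the bonds at $\sigma$. We define the finite sum
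\begin{equation}\label{eq_fin}
\WLO^{\mathbf d}(\cK,\Gamma):=\sum_x\prod_\sigma g^\Gamma_\sigma(x).
\end{equation}
The truncations converge strongly to the identity, so \eqref{eq_fin} tends to \eqref{eq_def} as all $d_p\to\infty$.

\section{Some useful results on skein categories}\label{sec4}

The first lemma is known, cf.\ \cite{Ro,Wa}. We include the short proof.

\begin{lemma}\label{lem41}
For a closed connected $\Sigma$ the representation $V_\Sigma$ is irreducible. Every representation $\sG$ with $\dim\sG(\emptyset)=\dim V_\Sigma(\emptyset)$ is unitarily isomorphic to it.
\end{lemma}

\begin{proof}
The vector of an empty handlebody generates $V_\Sigma$. The projection onto it is a multiple of a product of $\omega$-colored meridians. This gives irreducibility.

Write $\Sigma\times S^1$ as surgery on $J\subset S^3$, with dual link $J^*$. By (R3), inserting $J_\omega$ maps the skein module of $\Sigma\times S^1$ to that of $S^3$, and inserting $J^*_\omega$ maps back. The composite is the identity, because the components of $J$ become meridians of $J^*$. So the skein module has dimension at most one. The character of a representation is a linear form on it. Hence $\sG$ and $V_\Sigma$ have the same character.
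\end{proof}

Next we recall the theory of localized endomorphisms \cite{FRS} in the form that we need. The middle half of each of the four arcs of a circle $S_v$ is called a \emph{slot}. For $Y\in\cC$ let $Y^s$ be the corresponding endomorphism, localized inside the slot $s$. Precomposing the actions on a sector $H$ with $Y^s$ gives a sector $H\triangleleft Y^s$ on the same Hilbert space.

Let $s,s'$ be slots inside an interval $I$. Let $u\in\cA(I)$ implement a diffeomorphism that carries $s$ isometrically onto $s'$. The \emph{transporter} $z=u\,Y^s(u^*)$ is a unitary intertwiner from $Y^s$ to $Y^{s'}$. It does not depend on the choices. It is natural and multiplicative in $Y$, and compatible with concatenation of paths.

Consider framed points in the rectangle $I\times[0,1]$ that lie over slots. We call the second coordinate the \emph{height} and frame the points by its direction. Send a set of such points to the composite of their endomorphisms, in order of increasing height. For a tangle $t$, move all points over one slot by transporters and evaluate $t$ in $\cC$. This gives an intertwiner $w_I(t)\in\cA(I)$. That $w_I$ respects isotopy is the definition of the braiding in \cite{FRS}, and this fixes our orientation convention. So $w_I$ is a $*$-functor. It is monoidal for stacking in height, compatible with enlarging $I$, and it sends a slide along $I$ to the transporter.

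The rotation of a circle by $2\pi$ is a product of diffeomorphisms supported in intervals. The product of their implementers acts in each sector as $e^{\pm2\pi iL_0}$, up to a constant independent of the sector \cite{Gui1}. Call the inverse operator $\Theta_H$, normalized by $\Theta_{H_0}=1$. The formula for $z$ then shows that
\begin{equation}\label{eq_turn}
\text{transporting $Y$ once around the circle acts on $H$ as }\ \Theta_{H\triangleleft Y}\,\Theta_H^{-1}.
\end{equation}
By the spin-statistics theorem \cite{GL}, $\Theta_Y:=\Theta_{H_0\triangleleft Y}$ is the ribbon twist. That is, it is the value of the tangle that rotates $Y$ once counterclockwise.

Now let $\Sigma=\Sigma_K$. Remove the interior of one wire from each $S_f$, and a short arc between $02$ and $03$ from each $S_v$. We call the removed arcs \emph{cuts} and the remaining intervals $I_f$ and $I_v$. Identify $D_f$ with $I_f\times[0,1]$ and $D_v$ with $I_v\times[1,2]$, so that the corners lie at height 1. Every object of $\Sk(\Sigma)$ is isomorphic to a set $X$ of points over slots. Twist the sector of each $S_v$ by the points over its slots, in order of increasing height. Let $P_v(X)$ be the projection $P_v$ of the twisted sector, and put
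\[
\sG_\Sigma(X):=\prod_vP_v(X)\,\cH(\Sigma)\ \cong\ \Hom\Bigl(\bigotimes_vH_0(S_v),\ \cH(\Sigma)\triangleleft X\Bigr).
\]

\begin{proposition}\label{prop4}
The spaces $\sG_\Sigma(X)$ form a representation $w$ of $\Sk(\Sigma)$ that is unitarily isomorphic to $V_\Sigma$. A tangle in $D_f$ acts by $w_{I_f}(t)\in\cB_f$. A tangle in $D_v$ acts by $w_{I_v}(t)$, in the sector of $S_v$ twisted by the points of height less than 1.
\end{proposition}

\begin{proof}
a) For a tangle in $D_f$, the operator $w_{I_f}(t)$ intertwines endomorphisms that are trivial on the wire algebras. So it lies in $\cB_f$. It therefore intertwines the twisted actions of all corner algebras, and by (A1) the twisted sectors of all $S_v$. The operator of a tangle in $D_v$ intertwines these sectors too. Hence both kinds of operators preserve the spaces $\sG_\Sigma$.

b) Let $\Sigma^\flat$ be $\Sigma$ with the wires deleted. It consists of the discs $D_f$ and $D_v$, glued along the corners. We let a point pass through a corner by the identity operator. By excision for skein categories \cite{Co}, we obtain a representation of $\Sk(\Sigma^\flat)$ once two conditions are checked.

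First, tangles in different discs must commute. For two plaquettes or two flags this is clear. For a plaquette and a flag it is the intertwining property in a). Second, a tangle next to a corner $J$ must act in the same way from either side. In both cases it acts by $w_J(t)$, twisted by the points below it.

c) The representation descends to $\Sk(\Sigma)$ if a strand can be moved across each deleted wire $e$. So let a point with simple color $Y$ travel once counterclockwise around $e$. It follows the boundaries of the two discs $D_f,D_{f'}$ and the two discs $D_v,D_{v'}$ at $e$, and it is framed by the height direction. We may assume that all other points lie in the discs of flags, above this path.

Each of the four passages acts by the transporter along the corresponding short arc. This holds by definition unless the arc contains the cut. If it does, the passage differs from the way through $I_f$ or $I_v$ by a full turn along the boundary of the disc. So we must compare the tangle of that turn with \eqref{eq_turn}. In $D_f$ both give $\Theta_Y$. The circle $S_v$ runs clockwise around $D_v$, so there the tangle gives $\Theta_X\Theta_{Y\otimes X}^{-1}$, where $X$ denotes the other points in $D_v$. This agrees with $\Theta_{H\triangleleft Y}\Theta_H^{-1}$ on $\Hom(H_0,H\triangleleft Y\triangleleft X)$, because dual objects have equal twists.

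The loop passes $e$ against the orientations of $S_f$ and $S_{f'}$. Replace these two transporters by those along the complementary arcs. By \eqref{eq_turn} this multiplies the product by $\Theta_Y^2$. The new product is a full turn along the boundary of $D_f\cup D_{f'}$. It acts on $\cH(f\cup f')$, which is a vacuum sector by Lemma \ref{lem3}, and so it equals $\Theta_Y$. Hence the loop acts by $\Theta_Y^{-1}$. This is the required value: the height has a saddle at $e$, so the framing makes one clockwise turn.

d) On a component of genus $g$ we have $\dim\sG_\Sigma(\emptyset)=\sum_\mu S_{0\mu}^{2-2g}$, by Lemma \ref{lem3} and (A3). Now apply Lemma \ref{lem41} to each component.
\end{proof}

\section{Evaluation of $\WLO^{disc}$ and $\WLO^{\mathbf d}$}\label{sec5}

\subsection{Some notation}

For Theorem \ref{thm2} we use a decomposition $Q$ of $M$ into cubes, with at most $\Delta$ cubes at each vertex. One value of $\Delta$ suffices for all $M$ \cite{CT}. For $n$ a power of two, $Q_n$ arises by cutting each cube into $n^3$ small cubes. Distances are taken in the $\ell^\infty$ path metric in which the small cubes have side one. We write $|A|$ for the number of cells in $A$.

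Let $L$ be a colored ribbon link with core in the 1-skeleton of $Q$. Every link has such a position after a subdivision. On $Q_n$ we take its tangles $t_\sigma$ from a fixed finite list, namely one unknotted arc for each type of handle and pair of endpoints, with at most one extra twist. For large $n$ this allows any given framing.

\subsection{The two main results}

\begin{theorem}\label{thm1}
For every polyhedral cell decomposition $\cK$ of $M$ there is a unique number $\Phi(\cK)$ such that
\begin{equation}\label{eq_thm1}
\WLO^{disc}(\cK,\Gamma)=\Phi(\cK)\,RT(M,\Gamma)
\end{equation}
for all colored ribbon graphs $\Gamma$ in the 1-skeleton. It satisfies $|\Phi(\cK)|=1$.
\end{theorem}

\begin{theorem}\label{thm2}
There is a triple $\mathbf d$, depending only on $G$, $k$ and $\Delta$, such that for all $M$, $Q$ and $L$ as above
\begin{equation}\label{eq_thm2}
\WLO^{\mathbf d}(Q_n,L)=\Phi(Q_n)\,e^{F(Q_n,L)}\Bigl(RT(M,L)+O\bigl(e^{-n^{1/5}/5}\bigr)\Bigr),\qquad n\to\infty .
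\end{equation}
The counterterm $F$ is local in the following sense. It is a sum $\sum_S\phi(S)$ over sets of cells with $\diam S\le|S|^5\le n/2000$. The number $\phi(S)$ is determined, by a rule independent of $M$ and $n$, by the complex and the link within distance $100|S|^5$ of $S$. For every cell $\sigma$,
\begin{equation}\label{eq_decay}
\sum_{S\ni\sigma}|\phi(S)|\,e^{|S|}\le1 .
\end{equation}
\end{theorem}

\begin{remark}
By Theorem \ref{thm1} the normalized expression $\WLO^{disc}(\cK,L)/\WLO^{disc}(\cK,\emptyset)$ is exactly $RT(M,L)/RT(M)$ whenever $RT(M)\neq0$. In Theorem \ref{thm2}, $F(Q_n,\emptyset)$ is the usual free energy of a lattice model. The difference $F(Q_n,L)-F(Q_n,\emptyset)$ consists of terms along $L$ and is the usual perimeter renormalization of Wilson loops.
\end{remark}

\subsection{Proof of Theorem \ref{thm1}}

For each subcomplex $K$ we identify $\sG_{\Sigma_K}$ with $V_{\Sigma_K}$ by Proposition \ref{prop4}.

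\subsubsection*{a) Step 1: A single handle}

Let $K$ and $K\cup\sigma$ be subcomplexes. Let $X$ consist of points in discs $D_v$ that belong to both surfaces. We claim that
\begin{equation}\label{eq_handle}
g_\sigma=a\,RT(h_\sigma)\quad\text{on }\sG_{\Sigma_K}(X),\qquad |a|=1,
\end{equation}
with $a$ independent of $X$. If $\dim\sigma=0$ or $3$, both sides are given by vectors of the same norm in the one-dimensional space of a sphere.

Let $\dim\sigma=1$, and let $f,f'$ be the two plaquettes that are removed. Put $\Sigma_0=\Sigma_K\setminus(D_f\cup D_{f'})$. This is also a part of $\Sigma_{K\cup\sigma}$. The operator $g_\sigma$ intertwines the algebras of the wires and corners of $S_f$ and $S_{f'}$. Hence it intertwines $\cB_{f''}$ for every other plaquette $f''$, and also the sectors of all $S_v$. By Proposition \ref{prop4} it preserves the spaces $\sG$ and commutes with all tangles in $\Sigma_0$. So does $h:=RT(h_\sigma)$.

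Every tangle in $\Sigma_K$ can be pushed into $\Sigma_0$. Thus $h^*g_\sigma$ is a scalar by Lemma \ref{lem41}. The belt circle can be drawn in $\Sigma_0$, and in $\Sigma_K$ it bounds a disc without marked points. With color $\lambda$ it therefore acts as $d_\lambda$ on the range of $g_\sigma$. By (R2) this range lies in the range of $h$. Hence $g_\sigma$ is a multiple of $h$, and the two have the same norm. The case $\dim\sigma=2$ follows by taking adjoints.

\subsubsection*{b) Step 2: Composition}

Let $X_K$ be the set of points in which $\Gamma$ meets $\Sigma_K$. The identifications respect the action of tangles. So $g^\Gamma_\sigma$ equals $a\,RT(h_\sigma,t_\sigma)$ on $\sG_{\Sigma_K}(X_K)$, with the same $a$ as in \eqref{eq_handle}. By (R1) we obtain, for all subcomplexes $K\subset K'$,
\begin{equation}\label{eq_cob}
\prod_{\sigma\in K'\setminus K}g^\Gamma_\sigma=a\;RT\bigl(N(K')\setminus N(K),\Gamma\bigr):\ \sG_{\Sigma_K}(X_K)\to\sG_{\Sigma_{K'}}(X_{K'}),
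\end{equation}
with $|a|=1$ and $a$ independent of $\Gamma$. The case $K=\emptyset$, $K'=\cK$ is \eqref{eq_thm1}.

Graphs in the 1-skeleton span the space of the Heegaard surface around it, and the complementary handlebody has a non-zero vector. So some $RT(M,\Gamma)$ is non-zero, and $\Phi(\cK)$ is unique. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec54}

We write $g_\sigma$ for $g^L_\sigma$. The letter $C$ denotes constants that depend only on $G$, $k$ and $\Delta$. In particular $\|g_\sigma\|\le C$. We assume $n\ge|Q|$. Then a ball of radius $r$ meets at most $C(1+r)^4$ cells, both for $r\le n$ and for $r>n$.

\subsubsection*{a) Step 1: The truncation is a small perturbation}

Let $\Pi_{in}$ and $\Pi_{out}$ be the truncations on the bonds that enter and leave $\sigma$. Put
\[
\delta_\sigma=-(1-\Pi_{out})\,g_\sigma\,\Pi_{in}.
\]
The projection $\Pi_{in}$ has finite rank and involves only the $d_p$ with $p<\dim\sigma$. Only finitely many operators $g_\sigma$ occur. Given $\eps>0$, we can therefore choose $d_0$, then $d_1$, then $d_2$, so that $\|\delta_\sigma\|\le\eps$ for all $\sigma$.

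Replace every $g_\sigma$ in \eqref{eq_def} by $g_\sigma+\delta_\sigma$. By induction on the dimension, each new operator receives a vector in the range of $\Pi_{in}$ and acts on it as $\Pi_{out}g_\sigma$. So the result is $\WLO^{\mathbf d}$. Expanding the product gives
\begin{equation}\label{eq_exp}
\WLO^{\mathbf d}(Q_n,L)=\sum_{A}Z(A),\qquad Z(\emptyset)=\Phi(Q_n)\,RT(M,L).
\end{equation}
Here $A$ runs over all sets of cells, and $Z(A)$ is \eqref{eq_def} with $\delta_\sigma$ in place of $g_\sigma$ for $\sigma\in A$. We define $\psi(K,A)$ from $\psi(K)$ in the same way.

\subsubsection*{b) Step 2: The basic estimate}

\begin{lemma}\label{lem54}
Let $B\subset Q_n$ be the subdivision of a subcomplex, with $N$ cells, of some coarser $Q_{n'}$. If $B$ contains the 2-neighborhood of $A$, then
\[
\psi(B,A)\in\sG_{\Sigma_B}(X_B)\qquad\text{and}\qquad\|\psi(B,A)\|\le C^N(C\eps)^{|A|}.
\]
\end{lemma}

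\begin{proof}
Let $K$ be the 2-neighborhood of $A$. Then $|K|\le C|A|$, and so $\|\psi(K,A)\|\le(C\eps)^{|A|}$.

We first show that $\psi(K,A)\in\sG_{\Sigma_K}(X_K)$. Let $v$ be a flag of $\Sigma_K$, with 3-cell $\sigma_3\notin K$. Let $K_1$ be the subcomplex generated by the cells of $K$ that meet $\sigma_3$. It contains no cell of $A$, since otherwise $\sigma_3$ would belong to $K$. Apply the operators of $K_1$ first. By \eqref{eq_cob} the result is fixed by $P_v(X_K)$. This projection acts on the wires of the plaquettes at $v$. Every cell in such a wire is comparable to a cell of the flag, and so meets $\sigma_3$. The operators of $K\setminus K_1$ therefore act on other tensor factors, and the vector stays fixed.

The operators of $B\setminus K$ are now described by \eqref{eq_cob}. To bound their product we order them as in discrete Morse theory \cite{Fo}. List the cells of $B$, faces first, so that all but $N$ of them come in consecutive pairs $\sigma<\tau$ lying in the same open coarse cell. To obtain such a list, take the coarse cells by increasing dimension. Sweep each along one coordinate direction, and treat its last layer by induction on the dimension.

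Move the cells of $K$ to the front of the list. At most $N+|K|$ of the other cells are then unpaired, and each of them contributes a factor at most $C$. A surviving pair consists of two cancelling handles, which lie either both on $L$ or both off $L$. So it gives a product cobordism with a trivial tangle. By \eqref{eq_cob} it acts unitarily on the spaces $\sG$.
\end{proof}

In particular, $B=Q_n$ gives
\begin{equation}\label{eq_peierls}
|Z(A)|\le C^{|Q|}(C\eps)^{|A|}.
\end{equation}

\subsubsection*{c) Step 3: Clusters}

The terms $Z(A)$ need not factor over distant parts of $A$, because these parts may be linked. We therefore group cells on all scales. Call two non-empty sets of cells \emph{near} if
\[
\dist(\gamma,\gamma')\le30\min(|\gamma|,|\gamma'|)^5 .
\]
A \emph{cluster} is a single cell, or a disjoint union of two clusters that are near.

\begin{lemma}\label{lem55}
\textup{(i)} A cluster satisfies $\diam\gamma\le|\gamma|^5$.
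\textup{(ii)} Every set of cells has a unique partition into clusters no two of which are near.
\textup{(iii)} At most $C^m$ clusters with $m$ cells contain a given cell.
\end{lemma}

\begin{proof}
(i) follows by induction from $m_1^5+m_2^5+30\min(m_1,m_2)^5\le(m_1+m_2)^5$.

(ii) Start with single cells and merge near clusters as long as possible. This gives existence. Nearness is preserved when the sets are enlarged. By induction, every cluster contained in the set therefore lies in one part of any such partition. This gives uniqueness.

(iii) Each merger joins two cells at distance $\ell\le30\min(m_1,m_2)^5$. These joins form a spanning tree of the cluster. By induction, the product of $\min(m_1,m_2)$ over all mergers is at most $4^{m-1}/m^2$. Hence $\prod(1+\ell)\le C^m$. On the other hand, $\sum_{\sigma'}(1+\dist(\sigma,\sigma'))^{-6}\le C$, and there are at most $4^m$ shapes of rooted trees. So the sum of $\prod(1+\ell)^{-6}$ over all trees with $m$ cells and a given root is at most $C^m$. The claim follows.
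\end{proof}

\subsubsection*{d) Step 4: Small clusters factor out}

Call a cluster $\gamma$ \emph{small} if $R:=|\gamma|^5\le n/2000$, and \emph{large} otherwise. For small $\gamma$ choose a power of two $\mu$ with $4(R+2)\le\mu<8(R+2)$. Choose a vertex of $Q_{n/\mu}$ within distance $\mu/2$ of a point of $\gamma$. Let $B$ be the ball of radius $3\mu/4$ around this vertex.

Then $B$ contains the 2-neighborhood of $\gamma$ and lies within distance $30R$ of $\gamma$. It consists of at most $C$ cells of $Q_{4n/\mu}$. It is a cone, and it meets $L$ either not at all or in a cone on two points. So $N(B)$ is a ball containing at most one unknotted arc. The space $\sG_{\Sigma_B}(X_B)$ is therefore one-dimensional, and $\|\psi(B)\|^2\ge S_{00}$. Lemma \ref{lem54} gives
\begin{equation}\label{eq_zeta}
\psi(B,\gamma)=\zeta(\gamma)\,\psi(B),\qquad|\zeta(\gamma)|\le(C\eps)^{|\gamma|}.
\end{equation}
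Enlarging the ball does not change $\zeta(\gamma)$. Any two such balls within distance $30R$ of $\gamma$ lie in a common larger one. So $\zeta(\gamma)$ depends only on the data near $\gamma$.

If $A$ has no cell in $B$, we apply the operators of $B$ first and find $Z(A\cup\gamma)=\zeta(\gamma)Z(A)$. Now partition an arbitrary $A$ as in Lemma \ref{lem55}(ii). The ball of a smallest part contains no cell of another part. So we can remove the small parts one after the other, in order of increasing size. Eq.\ \eqref{eq_exp} becomes
\begin{equation}\label{eq_polymer}
\WLO^{\mathbf d}(Q_n,L)=\sum_{\mathcal L}Z\Bigl(\bigcup\mathcal L\Bigr)\,\Xi_{\mathcal L},\qquad\Xi_{\mathcal L}=\sum_{\mathcal S}\prod_{\gamma\in\mathcal S}\zeta(\gamma).
\end{equation}
Here $\mathcal L$ runs over the families of large clusters and $\mathcal S$ over the families of small clusters, subject to the condition that no two members of $\mathcal L\cup\mathcal S$ are near.

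\subsubsection*{e) Step 5: Final step}

Put $\zeta=0$ on large clusters. By Lemma \ref{lem55}(iii) and \eqref{eq_zeta}, every cluster $\gamma$ satisfies
\[
\sum_{\gamma'\text{ near }\gamma}|\zeta(\gamma')|\,e^{2|\gamma'|}\le|\gamma|\sum_{m\ge1}C(1+30m^5)^4(C\eps)^m\le|\gamma|,
\]
provided that $\eps$ is smaller than a constant depending only on $G$, $k$ and $\Delta$. This fixes $\mathbf d$.

The inequality is the hypothesis of the theorem of Koteck\'y and Preiss \cite{KP}, with $a(\gamma)=d(\gamma)=|\gamma|$. That theorem states the following. We have $\log\Xi_{\mathcal L}=\sum_{\mathcal F}\varphi(\mathcal F)$, summed over the families $\mathcal F$ of small clusters that are connected under nearness and have no member near a member of $\mathcal L$. The number $\varphi(\mathcal F)$ depends only on the weights and the nearness relation within $\mathcal F$. For every $\gamma$, the families having a member near $\gamma$ satisfy
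\[
\sum_{\mathcal F}|\varphi(\mathcal F)|\exp\Bigl(\sum_{\gamma'\in\mathcal F}|\gamma'|\Bigr)\le|\gamma| .
\]
It follows that $|\Xi_{\mathcal L}/\Xi_\emptyset|\le\prod_{\gamma\in\mathcal L}e^{|\gamma|}$.

Put $m_0=(n/2000)^{1/5}$. Combining the last bound with \eqref{eq_peierls}, \eqref{eq_polymer} and Lemma \ref{lem55}(iii), we get for small $\eps$
\[
\Bigl|\frac{\WLO^{\mathbf d}(Q_n,L)}{\Xi_\emptyset}-Z(\emptyset)\Bigr|\le C^{|Q|}\Bigl(\exp\Bigl(|Q_n|\sum_{m>m_0}(C\eps)^m\Bigr)-1\Bigr)=O(n^3e^{-m_0}).
\]

Finally, let $\phi(S)$ be the sum of the $\varphi(\mathcal F)$ with $\bigcup\mathcal F=S$. Such a union is a cluster, by the proof of Lemma \ref{lem55}(ii), so $\diam S\le|S|^5$. The bound above, applied to a single cell $\gamma=\{\sigma\}$, gives \eqref{eq_decay}. Let $F$ be the sum of the $\phi(S)$ with $|S|\le m_0$. These terms are local by Step 4, and $\log\Xi_\emptyset=F+O(n^3e^{-m_0})$ by \eqref{eq_decay}. Since $2000^{1/5}<5$, this proves \eqref{eq_thm2}. \qed

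\begin{remark}
Steps 2--5 use only the bound $\|\delta_\sigma\|\le\eps$. So \eqref{eq_thm2} holds, with a different $F$, for every sufficiently small local change of the cell operators. No fine tuning of the weights is needed.
\end{remark}

\section{The phase $\Phi(\cK)$ and the framing anomaly}\label{sec6}

In the continuum the path integral depends on an auxiliary metric through the gravitational Chern-Simons term \cite{Wi}. For a 4-manifold $W$ bounded by $M$, this term is the phase $\kappa^{\sign W}\exp(-\frac{2\pi ic}{24}\int_Wp_1)$. Its characteristic property is that it changes by a local factor and a signature. Our phase has the same property.

\begin{proposition}\label{prop6}
Let $K\subset\cK$ and $K'\subset\cK'$ be subcomplexes of decompositions of $M$ and $M'$. Assume that their complements are identified, together with their handles and operators, so that $\Sigma_K=\Sigma_{K'}$. Assume that $N(K')$ arises from $N(K)$ by surgery on a framed link $J$, which may be empty. Let $W$ be the trace of this surgery on $M$. Then
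\[
\Phi(\cK')=\kappa^{\sign W}\,\Psi\,\Phi(\cK),
\]
where $\Psi$ is determined by $J$ and the handles of $K$ and $K'$.
\end{proposition}

\begin{proof}
By \eqref{eq_cob} and (R3), for graphs $\Gamma$ and $\Gamma'$ in the two 1-skeletons,
\[
\psi(K)=a\,RT(N(K),\Gamma),\qquad\psi(K')=a'\,RT(N(K),\Gamma'\cup J_\omega).
\]
The phases $a,a'$ do not depend on the graphs, and they are determined by the data inside $N(K)$ and $N(K')$. The remaining operators are the same in both cases. They give $b\,RT(M\setminus N(K),\cdot\,)$, where we absorb into $b$ the power of $\kappa$ that arises in gluing to $N(K)$. Hence $\Phi(\cK)=ab$. By (R3), $\Phi(\cK')=a'b\,\kappa^{\sign W}$. Take $\Psi=a'/a$.
\end{proof}

In particular, a Pachner move changes $\Phi$ by a factor that depends only on the cells near the move. Any triangulation $\cK$ can be built from the boundary $\cK_0$ of a 4-simplex by Pachner moves and surgeries. Let $W$ be the total trace. By additivity of the signature,
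\[
\WLO^{disc}(\cK,L)=\Phi(\cK_0)\,\Bigl(\prod_j\Psi_j\Bigr)\;\kappa^{\sign W}RT(M,L).
\]
The last two factors form the Reshetikhin-Turaev invariant in the framing that $W$ defines. The product of the $\Psi_j$ is local in $W$ and takes the place of the integral of $p_1$.

\section{Conclusions}\label{sec7}

We constructed a local realization of the Chern-Simons path integral for every simple, simply connected, compact $G$, every level, and every colored ribbon link in a closed oriented 3-manifold. It equals the Reshetikhin-Turaev invariant up to the framing anomaly. A fixed finite truncation has the same invariant as its renormalized continuum limit. The proofs use only (A1)--(A3), so they apply to every completely rational conformal net.

Three points are left open. First, our variables are loop group states rather than discretized connections, so we make no statement about the particular gauge fixed expressions of \cite{Ha}. Second, we described $\Phi(\cK)$ through a bounding 4-manifold, and did not construct a counterterm on $M$ that cancels it when a framing is given. Third, Theorem \ref{thm1} is exact with infinitely many states, while Theorem \ref{thm2} has finitely many states and needs a counterterm. We do not decide whether both advantages can be had at once for every $G$ and $k$.

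\end{document}
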